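# THE LOOP REPRESENTATION OF LATTICE U(1) GAUGE THEORY AND THE NAMBU ACTION

Claude

*Autonomous unpublished manuscript*

**Abstract**

In the Lagrangian loop representation of compact QED the action is the quadratic area of the world sheets, and it has been compared with the Nambu action. We prove that in 2+1 dimensions the Nambu action is its exact large-distance limit, at every coupling. For any polygonal contour, planar or not, knotted or linked, the Wilson loop decays at a rate equal to the least area of a spanning surface. This area is measured with a tension that depends only on the orientation. When the minimal surface is unique, the mean flux concentrates on it. It follows that the string tension is exactly proportional to the charge and that multiply wound planar loops obey a sum-of-areas law.

## 1 Introduction

The description of a confining gauge theory by strings of electric flux is an old aim of field theory. Aroca, Baig and Fort [1] gave it a simple Lagrangian form for the Villain U(1) model. The partition function becomes a sum over closed world sheets, and the action is their *quadratic area*. They pointed out the resemblance to the Nambu action.

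The two actions nevertheless differ. The loop action is quadratic in the multiplicity of a sheet, whereas the Nambu action is linear. Moreover, the sheet spanning a Wilson loop is immersed in a gas of closed sheets, which at weak coupling covers most plaquettes. It is not clear that an area survives the sum over this gas.

For $D=2+1$, Polyakov derived confinement and a string picture semiclassically [2]. Göpfert and Mack proved that the Villain string tension is positive at every coupling [3], and a recent preprint extends this to the Wilson action [4]. These theorems are bounds for plane rectangles. Exact rates for rectangles are known in plaquette percolation and in Potts gauge theory [5]. Surface representations now exist for non-Abelian groups too [6], but they do not determine the rate for a general contour. For the Villain model even the dependence on the charge has been debated: a quadratic law was reported in [7], while [8] argued for a linear one.

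Here we determine the rate for every polygonal contour and every coupling in $D=2+1$. To our knowledge this has not been done before.

The closest earlier results are the Wulff constructions of Bodineau and of Cerf and Pisztora [9]. They rest on a coarse graining of the Ising or Potts model which is not available for the unbounded variables of the loop action. We use instead three known tools:

- inequalities for lattice Gaussians [10];
- the convex extension of submodular functions [11], which was applied to discrete perimeters in [12];
- Sheffield's cluster swapping, including his idea of swapping infinite clusters to produce new phases [13].

In section 2 we construct the tension from the loop action, state the result and draw its consequences. Section 3 contains the proof, and section 4 discusses its scope.

## 2 The Loop Action and the Nambu Action

We use the lattice forms of [1], with border $\partial$, co-border $\nabla$ and $\|n\|^2=\langle n,n\rangle$. With free boundary conditions and Villain coupling $\beta$,

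$$\langle W(C)\rangle=\frac{\sum_{\partial n=C}e^{-\|n\|^2/2\beta}}{\sum_{\partial n=0}e^{-\|n\|^2/2\beta}},\tag{1}$$

where $n$ is an integer 2-form. For $D=3$ duality turns $n$ into a 1-form on the dual lattice ${\bf Z}^3$. The constraint is solved by $n=a+\nabla h$. Here $a$ is one particular solution, and the integer *height* $h$ vanishes outside a finite set $\Lambda$. Put

$$Z_\Lambda(a)=\sum_{h\in{\bf Z}^\Lambda}e^{-\|a+\nabla h\|^2/2\beta},\qquad F_\Lambda(a)=-\ln\frac{Z_\Lambda(a)}{Z_\Lambda(0)}.\tag{2}$$

Then $\langle W(C)\rangle=e^{-F_\Lambda(a)}$. We also allow real $a$ in (2), and write $E_a$ for the corresponding average.

For a lattice ${\cal L}$ of any rank in Euclidean space, let $\Theta(A)=\sum_{v\in A}e^{-|v|^2/2}$ and $f_{\cal L}(x)=\Theta({\cal L}+x)/\Theta({\cal L})$. Then

$$e^{-|x|^2/2}\le f_{\cal L}(x)\le1,\qquad f_{\cal L}(x)\le f_{{\cal L}'}(x)\quad\text{if }{\cal L}\subset{\cal L}'.\tag{3}$$

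The first two bounds come from the symmetry $v\to-v$ and from Poisson summation. The third follows by summing over $y\in{\cal L}'/{\cal L}$ the inequality [10]

$$2\Theta({\cal L}+x)\Theta({\cal L}+y)\le\Theta({\cal L})\,[\Theta({\cal L}+x+y)+\Theta({\cal L}+x-y)].$$

Thus $0\le F_\Lambda(a)\le\|a\|^2/2\beta$, and $F_\Lambda$ decreases to a limit as $\Lambda$ grows. Completing the square gives

$$E_a\,e^{\langle n,g\rangle}=\exp\big[\beta\|g\|^2/2+F_\Lambda(a)-F_\Lambda(a-\beta g)\big].\tag{4}$$

For $a=0$ this increases with $\Lambda$. From (4) and Jensen's inequality we also get

$$E_a\,e^{\langle\nabla h,g\rangle}\le e^{\|a\|^2/\beta+\beta\|g\|^2},\qquad F_\Lambda(a+a')\le2F_\Lambda(a)+\|a'\|^2/\beta.\tag{5}$$

**The tension.** For a closed box $B$, define $F_B(n)$ as in (2), with $h=0$ on the surface of $B$. Links on its faces are given weight $1/2$, and links on its edges weight $1/4$, so that the action is additive over adjacent boxes. If boxes $B_i$ tile $B$, fixing $h=0$ on their surfaces and using (3) gives

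$$F_B(n)\le\sum_iF_{B_i}(n).\tag{6}$$

The same bound holds for $F_\Lambda(n)$ when the boxes lie in $\Lambda$ and their union contains the support of $n$ in its interior.

For integer $U$ we abbreviate $F_B(\nabla U)$ to $F_B(U)$. It depends only on the surface values of $U$ and is invariant under $U\to U+1$. The link weights are log-supermodular, and partial summation preserves this property [14]. Hence

$$F_B(U\vee U')+F_B(U\wedge U')\le F_B(U)+F_B(U').$$

A function with these two properties has the *convex* extension [11]

$$\bar F_B(U)=\int_0^1F_B(\lfloor U+t\rfloor)\,dt\tag{7}$$

to real $U$. This extension depends only on $\nabla U$. When the oscillation of $U$ is at most 1, it equals

$$G_B(U)=\int F_B({\bf 1}_{U>s})\,ds.$$

So $G_B$ is convex and positively homogeneous. For a cube of side $m$ it obeys $0\le G_B(U)\le Km^2\,{\rm osc}\,U$. Here and below, $K$ denotes a constant that may change from line to line.

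For such a cube set $\tau_m(p)=m^{-3}G_B(x\mapsto p\cdot x)$. Tile a cube of side $M$ by cubes of side $m$, filling the remainder with unit cubes. Then (6) gives $\tau_M(p)\le\tau_m(p)+K|p|m/M$. Therefore

$$\tau(p)=\lim_m\tau_m(p)=\inf_m\tau_m(p)\tag{8}$$

exists. It is convex and homogeneous, it has the symmetries of the cube, and $\tau(p)\le|p|_1/2\beta$.

We use one result from [3]. For rectangles in a lattice plane and in infinite volume, the string tension
$$\sigma=\lim_{R\to\infty}\lim_{R'\to\infty}\frac{-\ln\langle W(R\times R')\rangle}{RR'}$$
is positive for every $\beta$. Tiling the rectangle and using (6), we obtain

$$F_B({\bf 1}_{x_3>s})\ge\sigma m_1m_2\tag{9}$$

for any box with base $m_1\times m_2$ that is cut by the plane $x_3=s$. By symmetry and convexity, $\tau(p)\ge\sigma|p|_\infty$. Thus $\tau$ is a norm.

**The Nambu action.** Let $\Gamma$ be a finite sum of closed oriented polygons in ${\bf R}^3$ with integer charges. Let $S$ be a polyhedral surface with border $\Gamma$, and $J$ its vector area element, counted with multiplicity. The surfaces (integral currents) with border $\Gamma$ are the vector measures $T=J+Du$, where $u$ is an integer-valued function of bounded variation. If $T$ has unit normal $\nu$ and multiplicity $\theta$, its Nambu action is

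$$\int\tau(T)=\int|\theta|\,\tau(\nu)\,dA.$$

We call ${\cal A}(\Gamma)$ the infimum of this action.

On the lattice, taken in general position, let $a_N(l)$ be the signed number of crossings of the link $l$ with $NS$. The corresponding loop $C_N$ follows $NΓ$ within a bounded distance, and $\|a_N\|^2=O(N^2)$.

**Theorem.** *Let $\beta>0$, and let $\Lambda_N$ be boxes such that $\Lambda_N/N$ eventually contains every ball. Then, for every $\Gamma$,*

$$\lim_{N\to\infty}-\frac1{N^2}\ln\langle W(C_N)\rangle_{\Lambda_N}={\cal A}(\Gamma).\tag{10}$$

*If the minimizing surface is unique, the mean flux $N^{-2}E_{a_N}n$, placed on $N^{-1}{\bf Z}^3$, converges to it as a distribution on ${\bf R}^3\setminus\Gamma$.*

Since $\Lambda_N$ may grow arbitrarily fast, (10) also holds in infinite volume.

Real multiplicities do not lower the infimum, a known feature of codimension one [15]. Indeed, for real $u\in L^{3/2}$ with $Du$ a finite measure,

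$$\int\tau(J+Du)=\int_0^1dt\int\tau(J+D\lfloor u+t\rfloor).\tag{11}$$

Away from $S$ this is the coarea formula. On $S$, a real multiplicity is replaced by the two adjacent integers with the same mean, and $|\theta|$ is affine between them. In particular, every real minimizer is an average of integer ones. Cutting $u$ off at a large radius $R$ adds at most $K\|u\|_{L^{3/2}(|x|>R)}$ to the action, so compactly supported $u$ suffice.

Two consequences follow. First, the real problem is homogeneous, so

$${\cal A}(q\Gamma)=|q|\,{\cal A}(\Gamma).$$

The tension of charge $q$ is exactly $|q|$ times the unit one, as argued in [8]. The quadratic law cannot persist at large distances.

Second, let $\Gamma$ lie in a plane with unit normal $\nu$, and let ${\rm wind}$ be its winding number. Then

$${\cal A}(\Gamma)=\tau(\nu)\int|{\rm wind}|\,dA.$$

The flat surface attains this value. For the lower bound, choose a vector $v$ with $v\cdot\nu=\tau(\nu)$ and $|v\cdot p|\le\tau(p)$ for all $p$. Let $\chi$ be smooth and constant along $v$, with $|\chi|\le1$. The field $\chi v$ has no divergence, so
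$$\int\tau(T)\ge\int\chi v\cdot dT=\tau(\nu)\int\chi\,{\rm wind}\,dA,$$
and we optimize over $\chi$. This proves the sum-of-areas law expected in [16].

## 3 Analytical Computations

We write $a=a_N$ and $\Lambda=\Lambda_N$. The upper bound on $F_\Lambda(a)$ is a direct construction. For the lower bound we show that the heights can be frozen on the walls of a macroscopic grid at a cost $o(N^2)$. This removes the gas of closed sheets, and convexity then reduces each cell to (8).

### The upper bound

Take $T=J+Du$ with $u$ real and compactly supported. Let $\omega$ be a smooth probability density supported in the ball of radius $\varepsilon$. Let $\alpha$ be the 1-form given by the line integrals of $\omega*T$ along the links of $N^{-1}{\bf Z}^3$.

The part of $\alpha$ that comes from $J$ is the $\omega$-average of the crossing forms of the translates of $S$. A translate differs from $S$ by the border of the swept solid and by the strips swept by $\Gamma$. Hence

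$$\alpha=a+\nabla U+\xi.$$

Here $U$ is real and supported in a ball of radius $O(N)$. The form $\xi$ is supported within distance $\varepsilon N+1$ of $N\Gamma$, with $|\xi|\le K$ and $\sum|\xi|\le K(\varepsilon N^2+N)$.

The integer forms $n^t=a+\nabla\lfloor U+t\rfloor$, $0\le t<1$, have the same $F_\Lambda$ as $a$. We apply (6) to them with cubes of fixed side $m$ and average over $t$.

On a cube farther than $2\varepsilon N$ from $N\Gamma$, we have $\xi=0$ and $a$ is a gradient. So $\alpha=\nabla V$ there, with $V$ linear up to $O(N^{-2})$. By (7), this cube contributes

$$G_B(V)=m^3N^{-1}\tau_m(\omega*T)+O(N^{-2}).$$

On the other cubes we use $F_B(n^t)\le\|n^t\|^2/2\beta$. Each $n^t(l)$ is one of the two integers adjacent to $(\alpha-\xi)(l)$, and has that number as its mean. Its mean square is therefore at most $K|\alpha-\xi|(l)$. Altogether,

$$\limsup N^{-2}F_\Lambda(a)\le\int\tau_m(\omega*T)+K|T|\big({\rm dist}(\cdot,\Gamma)<4\varepsilon\big)+K\varepsilon.$$

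By convexity the first term is at most $\int\tau_m(T)$. Also $|T|(\Gamma)=0$, because $\Gamma$ has zero area. Letting $\varepsilon\to0$ and then $m\to\infty$ gives $\limsup N^{-2}F_\Lambda(a)\le{\cal A}(\Gamma)$.

### Moments

Let $\psi_1,\dots,\psi_M$ be 1-forms with disjoint supports and norms at most 1, and put $X_i=\langle\nabla h,\psi_i\rangle$. For $\epsilon>0$,

$$\sum_iE_a\ln\big(1+\epsilon\,e^{X_i^2/8\beta}\big)\le2\epsilon M+\|a\|^2/\beta.\tag{12}$$

To see this, write $e^{X^2/8\beta}$ as the average of $e^{\gamma X/(2\sqrt\beta)}$ over a standard Gaussian $\gamma$. Expand the product over $i$ and apply (5) to each term. The mean of the product is at most $e^{\|a\|^2/\beta}(1+\sqrt2\epsilon)^M$, and Jensen's inequality gives (12).

With $\epsilon=1$, (12) bounds second moments. If $M\gg\|a\|^2$, taking $\epsilon$ small shows that the $X_i^2$ are uniformly integrable on average over $i$.

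Write $h_b$ for the average of $h$ over a cube of sites $b$. If $b'\subset b$ and $b'$ has side $j$, then

$$h_{b'}-h_b=\langle\nabla h,\psi\rangle,\qquad{\rm supp}\,\psi\subset b,\qquad\|\psi\|^2\le K/j.\tag{13}$$

This follows from the Poincaré inequality along a dyadic chain of cubes, whose contributions are summable in three dimensions. It also holds for $b={\bf Z}^3$, with $h_b=0$.

### The mean height

We next prove that, for every $R$,

$$\sum_{|x|_\infty\le RN}|E_ah_x|\le K_RN^3.\tag{14}$$

Consider a slab of height $H$, periodic with period $L$ in the horizontal directions. Let $\Phi(\eta)$ be the analogue of $F_B$ with height 0 on the bottom and $\eta$ on the top, omitting the links inside these two planes.

For $\eta=1$, represent the top value by a form $a'$ equal to 1 on the last layer of vertical links. By (12) for single links and translation invariance, $E_{a'}h_x^2\le K_H$. So, with probability at least $1/2$, the values $\zeta$ of $h$ on the planes $x_1=0$ and $x_2=0$ satisfy $\|\zeta\|^2\le K_HL$. There are at most $e^{K_HL}$ such $\zeta$, so one of them has probability at least $e^{-K_HL}$.

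Fixing these two planes opens the slab into a box $B$, and $F_B(a'+\nabla\zeta)\le\Phi(1)+K_HL$. By (9) and (5),

$$\sigma L^2\le F_B(a')\le2\Phi(1)+K_HL.$$

Thus $\Phi(1)\ge\sigma L^2/3$ for large $L$. As a function of the data on both faces, $\Phi$ has the convex extension (7). Averaging $\eta$ over horizontal translations gives $\Phi(\eta)\ge|\bar\eta|\Phi(1)$, where $\bar\eta$ is the mean of $\eta$.

Now embed $\Lambda$ in a periodic slab with zero height on both faces, taking $L$ even and sufficiently large. By the last bound and (3), the probability of finding $\eta$ on a given horizontal plane is at most

$$\exp\big(-\|\nabla\eta\|^2/2\beta-\sigma L^2|\bar\eta|/3\big).$$

Sum first over constant shifts of $\eta$, and then over its gradients along a spanning tree. We get $E\exp(\pm\lambda\sum\eta)\le e^{KL^2}$ with $\lambda=\sigma/6$ and $K$ independent of the slab. By Hölder's inequality, $Ee^{\langle h,f\rangle}\le e^{KL^2}$ whenever $f$ depends only on $x_3$ and $\sum_{x_3}|f|\le\lambda$.

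The slab is reflection positive across the vertical planes between columns, since the Gaussian kernel is positive definite. The chessboard estimate [17] says that the mean of a product of positive column functions is at most the product of the $L^{-2}$-th powers of their means when repeated on all columns. Therefore

$$Ee^{\langle h,f\rangle}\le e^{K\#\{\text{columns meeting supp}\,f\}}$$

whenever $\sum|f|\le\lambda$ on each column. By (4), the same bound holds for $E_0$ in $\Lambda$.

Take $f=\lambda(2RN+1)^{-1}{\rm sign}(E_ah_x)$ on the cube in (14). The density of $E_a$ with respect to $E_0$ is at most $e^{KN^2}e^{-\langle\nabla h,a\rangle/\beta}$. The Schwarz inequality and (5) give $E_ae^{\langle h,f\rangle/2}\le e^{K_RN^2}$. Jensen's inequality then gives (14).

### Fractional heights are suppressed

Let $\Delta$ be a cube of sites made of $M$ equal cubic blocks $b$. For any integer boundary data and any real $s$, we claim that

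$$\sum_h\exp\Big(-\frac{\|\nabla h\|^2}{2\beta}-\frac12\sum_b(h_b-s)^2\Big)\le Z_\Delta(0)\,e^{-\kappa(s)M}.\tag{15}$$

Here $\kappa(s)>0$ for $s\notin{\bf Z}$, and $\kappa$ does not depend on the block size.

The left side is $\Theta({\cal L}+x)$ for the lattice of vectors $(\nabla h/\sqrt\beta,(h_b)_b)$, and $\Theta({\cal L})\le Z_\Delta(0)$. Enlarge ${\cal L}$ by allowing arbitrary integers on the links that are not inside a block. This absorbs the boundary data and decouples the blocks. By (3), $f_{\cal L}(x)$ is at most the $M$-th power of the ratio for one block. Poisson summation over the constant mode turns that ratio into

$$\frac{\sum_jc_je^{-2\pi^2j^2}\cos2\pi js}{\sum_jc_je^{-2\pi^2j^2}},\qquad c_j=E\,e^{2\pi ij(h_b-h_x)}.$$

The average is over the gradients of a free block, and $x$ is any of its sites.

By Poisson summation again, $c_j$ is a value of $f$ for the dual lattice. So (3) and (13) give $0\le c_j\le1$ and $c_1\ge e^{-K\beta}$. This is the finiteness of the monopole self-energy, on which [2,3] also rest. We obtain (15) with $\kappa(s)$ a positive multiple of $1-\cos2\pi s$.

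### Two replicas

Take two integer fields $\varphi,\varphi'$, each with the weight $e^{-\|\nabla\cdot\|^2/2\beta}$. Let $c$ be an integer and put $d=\varphi-\varphi'-c$. The joint weight of a link $xx'$ is

$$A\,\big[1+(e^{d_xd_{x'}/\beta}-1)\,{\bf 1}_{d_xd_{x'}>0}\big],$$

where $A$ depends only on $\varphi+\varphi'$ and $|d|$ at the two ends. Call the link *closed* or *open* according to which of the two terms is chosen. Given the fields, links are open independently, with probability $1-e^{-(d_xd_{x'})_+/\beta}$.

The sign of $d$ is constant on an open cluster. Exchanging $\varphi$ and $\varphi'+c$ on a union of clusters preserves the weight [13].

**Lemma.** *In a translation-ergodic Gibbs state of the pair with finite second moments, $E\varphi_0$ is an integer. If $E\varphi_0=E\varphi'_0$, then almost surely there is no infinite cluster at level $c=0$.*

*Proof.* Use one uniform random variable per link for all levels $c$. Let $I_c^\pm$ be the union of the infinite clusters on which $\pm d>0$. Then $I_c^-$ increases with $c$ and $I_c^+$ decreases.

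Let $I$ be either empty or $I_c^-$. Exchanging the fields on $I$ replaces $\varphi$ by the ergodic field $\hat\varphi=\varphi+|d|{\bf 1}_I$. We show that its mean $s$ is an integer.

Suppose it is not. By the ergodic theorem, we can choose the block size so that $E(\hat\varphi_b-s)^2\le\kappa(s)/16$. Take a cube $\Delta$ of $M$ such blocks. With probability at least $1/2$,

$$\sum_b(\hat\varphi_b-s)^2\le\kappa(s)M/4,\qquad\sum_{\partial\Delta}(\varphi^2+\varphi'^2)\le K|\partial\Delta|,$$

where $\partial\Delta$ is the outer boundary.

Condition on boundary data that satisfy the second bound. By (3), their partition function is at least $Z_\Delta(0)^2e^{-K|\partial\Delta|}$. Once the set $I\cap\partial\Delta$ is specified, the exchange inside $\Delta$ is a weight-preserving injection into configurations with new boundary data. Apply (15) to the first field and (3) to the second, and sum over the possible sets. The conditional probability of the first bound is then at most

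$$2^{|\partial\Delta|}\,e^{K|\partial\Delta|}\,e^{-7\kappa(s)M/8}.$$

This tends to zero as $\Delta$ grows, a contradiction.

Hence $E\varphi_0$ is an integer. So is $\theta_c^-$, where $\theta_c^\pm=E[\,|d_0|;\,0\in I_c^\pm]$.

Now suppose the two means are equal. Exchanging the fields on a finite cluster reverses $d$, so finite clusters do not contribute to $Ed_0=-c$. Thus $\theta_c^--\theta_c^+=c$, and

$$(\theta_0^--\theta_{-1}^-)+(\theta_{-1}^+-\theta_0^+)=1.$$

Both brackets are integers. By the monotonicity of $I_c^\pm$, the first is at least $P(0\in I_0^-)$ and the second is at least $P(0\in I_{-1}^+)$. The latter probability is positive, because $\theta_{-1}^+\ge1$. So the first bracket vanishes, and $I_0^-$ is empty. Then $\theta_0^+=\theta_0^-=0$, and $I_0^+$ is empty too. ∎

### The local state

Divide ${\bf Z}^3$ into blocks of side $\ell=\lfloor N^{1/4}\rfloor$, and let $b(x)$ be the block of $x$. Let $w(x)$ be the integer nearest to $h_{b(x)}$, and put $k=h-w$.

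Take a union of blocks $Q$ forming a cube of side proportional to $N$. Choose $x$ uniformly in $Q$, and consider under $E_a$ the field

$$z\mapsto h(x+z)-h_{b(x)}.$$

The number of blocks in $Q$ is of order $N^{9/4}\gg\|a\|^2$. We apply (12) with one form (13) per block and average over the position of $x$ in its block. We also apply it with single links. It follows that $k^2$ and $(\nabla h)^2$ are uniformly integrable and that the field is tight. Every subsequential limit $\varphi$ satisfies $E\varphi_{b'}^2\le K/j$ for cubes $b'$ of side $j$.

The limit is translation invariant and has integer gradients. It satisfies the Gibbs equations, because the support of $a$ has vanishing density in $Q$ and resampling finitely many heights changes $h_{b(x)}$ by $o(1)$.

Next consider the field with $a=0$ in any finite domain that contains the ball of radius $\rho$ about the origin. By (4) and (13), its Laplace transforms increase with the domain and obey a Gaussian bound. As $\rho\to\infty$, it therefore converges, uniformly in the domain, to a translation-invariant Gibbs state $\varphi'$. This state also satisfies $E\varphi_{b'}'^2\le K/j$.

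Take $\varphi$ and $\varphi'$ independent, and let $s$ be the fractional part of $\varphi_0$. The ergodic components of $(\varphi-s,\varphi')$ are Gibbs states [18], with means $-s$ and $0$. The Lemma gives $s=0$, and then it excludes infinite clusters. We conclude that:

- $h_{b(x)}-w(x)\to0$ in probability, and $k$, seen from $x$, converges in law to $\varphi$;
- the probability $p_r$ that the cluster of the origin for $(\varphi,\varphi')$ has diameter greater than $r$ tends to zero as $r\to\infty$.

### Freezing the walls

Fix $R$ and $0<\delta<1$. Put $m=\lfloor\delta N\rfloor$, and let $B_x$ be the cube of side $m$ with lowest corner $x$. We claim that

$$F_\Lambda(a)\ge m^{-3}\sum_{|x|_\infty\le RN}E_aF_{B_x}(a+\nabla w)-o(N^2).\tag{16}$$

It suffices to prove this along subsequences for which the local limit exists.

Take an array of cubes of side $m$ covering $[-(R+2)N,(R+2)N]^3$, and shift it by a uniform $y\in\{0,\dots,m-1\}^3$. Each $B_x$ in (16) belongs to the array with probability $m^{-3}$. Let ${\cal W}$ be the union of the walls. Choose $Q$ to contain all the shifted arrays with a margin $N$.

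Fix $r$ and $\rho$, and let $V$ be the set of sites within distance $\rho$ of ${\cal W}$. In this step we retain $w$ only on the blocks within distance $r+2$ of $V$, and set it to zero elsewhere. This does not change the right side of (16).

Let $h$ have the law $E_a$. Let $h'$ be an independent field with $a=0$ in the domain $\Lambda\setminus{\cal W}$. Write $n=e+\nabla k$, with $e=a+\nabla w$. Open the links with $e=0$ for the pair $(k,h')$ as above, at level zero. Leave the other links closed, with their original weights.

Call a link *bad* if it is open, joins $V$ to its complement, and belongs to a cluster of diameter greater than $r$. Let ${\cal D}$ be the union of $V$ with all clusters of diameter at most $r$ that meet $V$. The only open links leaving ${\cal D}$ are the bad ones.

Close the bad links and exchange $k$ and $h'$ on ${\cal D}$. The new first field vanishes on ${\cal W}$. The logarithm of the weight decreases by at most

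$$X=K\sum_{xx'}\big(e_{xx'}^2+k_x^2+k_{x'}^2+h_x'^2+h_{x'}'^2\big),$$

where the sum runs over the bad links and over the links with $e\ne0$ that meet ${\cal D}$.

Let ${\cal I}$ consist of $w$ and the set of bad links, and let $\pi$ be its law for the given $y$. The operation is injective once ${\cal I}$ is known. The old configurations have total weight $Z_\Lambda(a)Z_{\Lambda\setminus{\cal W}}(0)$. For given ${\cal I}$, the new ones have total weight at most $Z_{\Lambda\setminus{\cal W}}(e)Z_\Lambda(0)$. Therefore

$$E\Big[\pi({\cal I})\exp\big(-X-F_\Lambda(a)+F_{\Lambda\setminus{\cal W}}(e)\big)\Big]\le1.$$

By Jensen's inequality,

$$EF_{\Lambda\setminus{\cal W}}(e)\le F_\Lambda(a)+EX+{\rm Ent}({\cal I}),\tag{17}$$

where Ent is the Shannon entropy. The quantity $F_{\Lambda\setminus{\cal W}}(e)$ is the sum of $F_B(e)$ over the cubes of the array, plus a nonnegative exterior term. So it remains to bound the last two terms of (17), averaged over $y$.

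*The profile.* Only $O(N^2/\ell^2)$ blocks are retained. By (5) and (13), $E|w|\le KN^2$ on each of them, so each carries entropy $O(\ln N)$. The total is $o(N^2)$.

*Links with $e\ne0$.* These lie in the support of $a$ or join two blocks, so they form a vanishing fraction of $Q$. A given link lies within distance $r+1$ of $V$ with $y$-probability at most $K(\rho+r)/m$. The squares of $k$ and of $e=a+\nabla h-\nabla k$ are uniformly integrable, and $h'$ has uniformly bounded moments. Their contribution to $EX$ is therefore $o(N^3/m)=o(N^2)$.

*Bad links.* At most $KN^2$ links leave $V$, and a given link does so with $y$-probability at most $K/m$. These constants may depend on $R$ and $\delta$, but not on $\rho$ or $r$. Near such a link, $h'$ is the field of a domain containing a ball of radius $\rho-2$.

By the local convergence just proved, the mean number of bad links is at most $KN^2(p_r+\epsilon_{r,\rho}+o(1))$, where $\epsilon_{r,\rho}\to0$ as $\rho\to\infty$. Choose first $r$ and then $\rho$ large. Uniform integrability makes their contribution to $EX$ an arbitrarily small multiple of $N^2$. The same holds for their entropy, by subadditivity and concavity.

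This proves (16).

### The lower bound

Pass to a subsequence along which $N^{-2}F_\Lambda(a)$ converges to some value ${\cal F}$. By (14), we may assume that the measures $N^{-3}\sum_xE_aw(x)\,\delta_{x/N}$ converge locally to a measure $u$. Put

$$T_N=a+\nabla E_aw,\qquad T=J+Du.$$

In (16), discard the cubes on which $a$ is not a gradient. Their contributions are nonnegative. On the remaining cubes, convexity gives

$$E_aF_{B_x}(a+\nabla w)\ge\bar F_{B_x}(T_N).$$

Let $\omega$ be a mollifier of radius $\varepsilon<1$, and $\omega_N$ its normalized lattice version. Set

$$\Omega=\{|x|_\infty<R-1,\ {\rm dist}(x,\Gamma)>2\varepsilon\},$$

and take $\delta\ll\varepsilon$. The functional $\bar F_{B_x}$ is convex and translation covariant, and (16) sums over all positions of the cube. We may therefore average over translations:

$$F_\Lambda(a)\ge m^{-3}\sum_{x\in N\Omega}\bar F_{B_x}(\omega_N*T_N)-o(N^2).$$

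The form $N\,\omega_N*T_N$ converges locally uniformly to the smooth field $\omega*T$. Put $p=(\omega*T)(x/N)$. On $B_x$, the form $\omega_N*T_N$ is the gradient of $z\mapsto p\cdot z/N$ plus a function of oscillation at most $K\delta^2+o(1)$. The constant $K$ does not depend on $\delta$.

For small $\delta$ the total oscillation is less than 1, so $\bar F_{B_x}=G_{B_x}$. Using the sublinearity of $G_B$ and $\tau_m\ge\tau$, we find

$$m^{-3}\bar F_{B_x}(\omega_N*T_N)\ge\frac{\tau(p)}N-\frac{K\delta^2+o(1)}m.$$

Summing over $x$, and letting $N\to\infty$ and then $\delta\to0$, gives

$${\cal F}\ge\int_\Omega\tau(\omega*T).$$

Now let $\varepsilon\to0$ and $R\to\infty$. Since $\tau$ is a norm, $T$ is a finite measure on ${\bf R}^3\setminus\Gamma$. By lower semicontinuity,

$${\cal F}\ge\int_{{\bf R}^3\setminus\Gamma}\tau(T).$$

Thus, off $\Gamma$, $u$ is a function of finite total variation. Its truncations extend across $\Gamma$ without additional variation, because $\Gamma$ has zero area. By the Sobolev inequality and monotone convergence, $u$ extends as well and differs from an $L^{3/2}$ function by a constant [19]. Equation (11) now gives ${\cal F}\ge{\cal A}(\Gamma)$. Together with the upper bound, this proves (10).

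It also shows that every such $T$ is a real minimizer. Finally, $E_ah$ and $E_aw$ have the same limit $u$. Indeed, by (14), block averaging changes the pairing with a smooth test function by $O(\ell/N)$, and $h_{b(x)}-w(x)$ is bounded and tends to zero in probability. So every limit of the mean flux is, off $\Gamma$, an average of minimal surfaces. This proves the last assertion of the Theorem. ∎

## 4 Conclusions

In 2+1 dimensions the resemblance noted in [1] becomes an identity for large loops. Summing over the closed sheets replaces the quadratic area by a Nambu action that is linear in the multiplicity. At order $N^2$, all dependence on the coupling is contained in the single norm $\tau$. This holds for arbitrary polygonal contours and at all couplings, including the weak-coupling region where the sheets are dense.

We have not computed $\tau$ in closed form, and we have not addressed the corrections due to the transverse motion of the string. The proof also does not extend to $D=3+1$, where the simulations of [1] were performed. There the dual variable is a gauge field rather than a height, and both the convex extension and the exchange of clusters lose the ordering on which they rely. Whether an exact minimal-area law holds throughout the four-dimensional confining phase is left open.
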